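\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, tikz}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gd}{gd}

\begin{document}

\title[Invisibility to a single pulse]{Invisibility to a Single Pulse:\\ Corners without Diffraction and the Sharp Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Interfaces reflect waves and corners diffract them, so one expects a single pulse to reveal any scatterer. This paper determines when that is true for the acoustic equation $\partial_t^2u=\dv(\gamma\nabla u)$ with one scalar coefficient. We construct an octagon made of $37$ homogeneous isotropic polygons that leaves a plane pulse exactly unchanged, at every exterior point and for all time. None of its corners diffracts. We then find the exact Sobolev regularity at which invisibility stops. In every dimension $n\ge2$, each nontrivial medium of class $H^{1/2}$ is detected by one pulse and an arbitrarily small receiver, whereas there are invisible media that belong to $H^s$ for all $s<1/2$. The proofs reduce invisibility to a quasilinear hyperbolic equation for the phase, for which the threshold is a theorem of Onsager type.
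\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Bao, Chen, Lu and Xiong \cite{BCLX1,BCLX2} recovered the visible corners of a rigid polygon, and the visible part of a cone, from one pulse and a small receiver. The receiver can be small because a corner sends a diffracted wave in every direction. For penetrable scatterers the corresponding question is the fixed angle inverse scattering problem, which is open in general. Its first case is detection, also called rigidity: can one pulse always tell an inhomogeneous medium from empty space?

We study this for the equation
\begin{equation}\label{wave}
\partial_t^2u-\dv(\gamma\nabla u)=0,\qquad (t,x)\in\R\times\R^n,\quad n\ge2 .
\end{equation}
It describes sound in a fluid of constant bulk modulus and density $1/\gamma$. For $n=2$ it also describes the out-of-plane magnetic field in a non-magnetic dielectric of relative permittivity $1/\gamma$. A \emph{medium} is a measurable function $\gamma$ that lies between two positive constants and equals $1$ outside a compact subset of an open ball $D$.

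Fix a nonzero $F\in C_c^\infty(\R)$. The incident wave is either the \emph{plane pulse} or the \emph{spherical pulse}
\[
u^{i}=F(t-x_1),\qquad\qquad u^i=\frac{F(t-|x|)}{|x|}\quad(n=3,\ 0\notin\overline D).
\]
The scattered wave $v=u-u^i$ is the solution of
\[
\partial_t^2v-\dv(\gamma\nabla v)=\dv\big((\gamma-1)\nabla u^i\big),\qquad v=0\ \text{ for }t\ll0 .
\]
The right side lies in $C_c^\infty(\R;H^{-1})$, so $v\in C^\infty(\R;H^1)$ with at most linear growth in $t$.

\begin{definition}
A medium is \emph{invisible} to the pulse if $v=0$ on $\R\times U$ for some nonempty open set $U\subset\R^n\setminus\overline D$.
\end{definition}

By Proposition \ref{phase} below, $v$ then vanishes everywhere outside $D$, for every profile $F$.

\subsection{Corners without diffraction}

Our first result shows that a pulse can miss a polygonal scatterer altogether.

\begin{theorem}\label{T1}
There is a medium $\gamma$ in $\R^2$ with the following properties.
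\begin{itemize}
\item It equals $1$ outside an octagon, which is divided into $37$ triangles and convex quadrilaterals.
\item It is constant on each of these cells and jumps across every edge, including the sides of the octagon.
\item It is invisible to the plane pulse.
\end{itemize}
\end{theorem}

\begin{remark}
The total wave is $F(t-\varphi(x))$, with $\varphi$ piecewise affine and equal to $x_1$ outside the octagon. So there are no reflected or diffracted waves in the interior either. The functions $e^{\pm ik\varphi}$ show that neither of the plane waves $e^{\pm ikx_1}$ is scattered at any wave number $k$. Thus fixed angle uniqueness fails for polygonal media, even with two opposite incident directions.
\end{remark}

\subsection{The threshold for detection}

Our second result says how rough an invisible medium has to be.

\begin{theorem}\label{T2}
Let $n\ge2$.
\begin{itemize}
\item[(i)] Suppose that $\gamma-1\in H^{1/2}(\R^n)$, or that $\gamma\in C^\alpha(\R^n)$ for some $\alpha>1/3$. If $\gamma$ is invisible to the plane pulse, or to the spherical pulse when $n=3$, then $\gamma=1$.
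\item[(ii)] For every ball $D$ and every $\varepsilon>0$ there is a medium that is invisible to the plane pulse and satisfies
\[
0<\|\gamma-1\|_{L^\infty}<\varepsilon,\qquad \gamma-1\in H^s(\R^n)\ \text{ for all } s<1/2 .
\]
\end{itemize}
\end{theorem}

Part (i) needs no assumption of smallness, sign, convexity or non-trapping.

\begin{remark}
From the hypothesis $\gamma-1\in H^{1/2}$ we use only
\begin{equation}\label{littleo}
\int_{\R^n}|\gamma(x+y)-\gamma(x)|^2\,dx=o(|y|)\qquad\text{as }y\to0 .
\end{equation}
For the medium of Theorem \ref{T1} this integral is $O(|y|)$. In the plane, detection therefore fails as soon as $o$ is replaced by $O$.
\end{remark}

\begin{remark}
The shape of the pulse matters. Proposition \ref{poly} shows that the spherical pulse detects every nontrivial medium made of finitely many homogeneous polyhedra in $\R^3$.
\end{remark}

\subsection{Discussion}

For a potential, Bayliss, Li and Morawetz \cite{BLM} showed that fixed angle data distinguish the zero potential, and Rakesh and Salo \cite{RS} proved uniqueness from two opposite plane waves. Sound speeds close to a constant were studied in \cite{MPS}. The work closest to Theorem \ref{T2}(i) is that of Oksanen, Rakesh and Salo \cite{ORS}, who proved rigidity theorems for smooth sound speeds and Riemannian metrics by means of distorted plane waves. Such waves are also the subject of Proposition \ref{phase}, but we obtain them from the low frequency expansion, which requires no regularity. In the constant density model the phase of an unscattered wave is harmonic, and this forces rigidity. For \eqref{wave} the phase solves
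\begin{equation}\label{zero}
\dv\frac{\nabla\varphi}{|\nabla\varphi|^2}=0,
\end{equation}
which is hyperbolic. Its shocks are the interfaces that the pulse crosses at Brewster's angle. We are not aware of an earlier proof of Theorem \ref{T2}(i) even for smooth $\gamma$.

The principle that corners scatter goes back to Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS}. It was developed for divergence form operators in \cite{CX,KSS} and for corners split into several sectors in \cite{RX}. See \cite{HV} for conditions under which plane waves always scatter. Non-scattering waves for special media are constructed in \cite{CHLX}, and non-uniqueness for one plane wave at one frequency is proved in \cite{DFL}. Isotropic cloaks that work in the limit of geometrical optics are described in \cite{ULS}. Theorem \ref{T1} is exact and holds at all frequencies at once.

Our methods draw on two other subjects. The proof of Theorem \ref{T2}(i) uses the commutator argument of Constantin, E and Titi \cite{CET} for the Euler equations, in the endpoint form of \cite{CCFS}. Part (ii) plays the role that \cite{BMNV} plays for those equations. The constructions use ideas from the theory of martensitic microstructure, since a Brewster interface is a twin boundary in the sense of the two-well problem \cite{BJ}. Once this is observed, planar examples with no regularity follow from the convex integration of M\"uller and \v Sver\'ak \cite{MS}. Lemma \ref{plate} is a quantitative variant of constructions of Conti and Theil \cite{CT,Co}. Sobolev regularity of such iterations was studied in \cite{RZZ}, and finite stress-free patterns for other families of wells appear in \cite{CKZ}.

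We do not settle whether one pulse distinguishes two arbitrary smooth media. Nor do we claim that the H\"older exponent $1/3$ is sharp, or that Theorem \ref{T1} has an analogue with finitely many polyhedra in $\R^3$.

\subsection*{Structure of the paper}
Section \ref{S2} characterizes invisible media by their phases. The two parts of Theorem \ref{T2} are proved in Sections \ref{S3} and \ref{S4}, and Theorem \ref{T1} in Section \ref{S5}.

\section{The phase of an invisible medium}\label{S2}

Write $L=\dv\gamma\nabla$. Put $\varphi^0=x_1$ for the plane pulse and $\varphi^0=|x|$ for the spherical pulse. Fix an open ball $D'\supset\overline D$, with $0\notin\overline{D'}$ in the spherical case.

\begin{proposition}\label{phase}
A medium is invisible to the plane pulse if and only if there is a Lipschitz function $\varphi$, equal to $\varphi^0$ outside $D$, such that
\begin{equation}\label{eik}
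\gamma|\nabla\varphi|^2=1,\qquad L\varphi=0\qquad\text{in }D'.
\end{equation}
The same holds for the spherical pulse, with $\varphi>0$ on $\overline{D'}$ and with $L(1/\varphi)=0$ as the second equation. The total wave is then $F(t-\varphi)$, respectively $F(t-\varphi)/\varphi$.
\end{proposition}

\begin{proof}
If $\varphi$ exists, the chain rule shows that the stated function solves \eqref{wave} in $\R\times D'$. It equals $u^i$ outside $D$ and for $t\ll0$. Hence it is the total wave, and the medium is invisible.

Conversely, let $\gamma$ be invisible. For $\tau>0$ the transform $\hat v(\tau)=\int e^{-\tau t}v\,dt$ solves $(\Delta-\tau^2)\hat v=0$ outside $\overline D$. It vanishes on $U$, hence outside $D$ by analyticity. For small $\tau>0$ we have $\hat F(\tau)\ne0$, and $w_\tau=\hat u(\tau)/\hat F(\tau)$ satisfies
\[
Lw_\tau=\tau^2w_\tau\ \text{ in }D',\qquad w_\tau-w^0_\tau\in H^1_0(D).
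\]
Here $w_\tau^0$ is $e^{-\tau x_1}$ or $e^{-\tau|x|}/|x|$, and elements of $H^1_0(D)$ are extended by zero. The solution of the Dirichlet problem in $D$ is analytic in $\tau$ near $0$. Writing $w_\tau=\sum_m(-\tau)^mh_m/m!$, we obtain
\[
Lh_m=m(m-1)h_{m-2}\ \text{ in }D',\qquad h_m-h_m^0\in H_0^1(D),
\]
where $h_m^0$ is $x_1^m$ or $|x|^{m-1}$.

If $g$ is an expression in the $h_m$, let $g^0$ be the same expression in the $h^0_m$, and set
\[
[g]=\int_D(g-g^0)\,dx,\qquad
\langle f,g\rangle=\int_D(\gamma\nabla f\cdot\nabla g-\nabla f^0\cdot\nabla g^0)\,dx .
\]
Take $\zeta\in C_c^\infty(D')$ equal to $1$ near $\overline D$. Testing the equations for $h_m$ and $h_m^0$ against $\zeta g$ and $\zeta g^0$ and subtracting gives
\begin{equation}\label{green}
\langle h_m,g\rangle=-m(m-1)[h_{m-2}\,g].
\end{equation}
In particular $\langle h_0,\cdot\rangle=\langle h_1,\cdot\rangle=0$. Applying \eqref{green} to $\langle h_4,h_0\rangle$ and $\langle h_3,h_1\rangle$, we find $[h_0h_2]=[h_1^2]=0$. Hence $\langle h_2,h_2\rangle=-2[h_0h_2]=0$.

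For the plane pulse, $h_0=1$. Put $\varphi=h_1$, which is bounded on $D$ by the maximum principle. Then
\[
\langle h_2,\varphi^2\rangle=-2[h_1^2]=0,\qquad
\langle\varphi^2,\varphi^2\rangle=\tfrac43\langle h_1,\varphi^3\rangle=0 .
\]
Since $(h_2-\varphi^2)^0=0$, it follows that
\[
\int_D\gamma|\nabla(h_2-\varphi^2)|^2\,dx=\langle h_2-\varphi^2,h_2-\varphi^2\rangle=0 .
\]
Thus $h_2=\varphi^2$, and $2=L(\varphi^2)=2\gamma|\nabla\varphi|^2$.

For the spherical pulse, $h_0$ lies between positive constants on $D$. Put $\varphi=1/h_0$. Then
\[
\langle h_2,\varphi\rangle=-2[1]=0,\qquad \langle\varphi,\varphi\rangle=-\tfrac13\langle h_0,h_0^{-3}\rangle=0 .
\]
As before $h_2=\varphi$, and so $2/\varphi=L(1/h_0)=2\gamma|\nabla\varphi|^2/\varphi$. In both cases $\nabla\varphi$ is bounded.
\end{proof}

\section{Detecting regular media}\label{S3}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Let $\varphi$ be given by Proposition \ref{phase}. Put $p=\nabla\varphi$ for the plane pulse and $p=\nabla(\varphi^3/3)$ for the spherical pulse. In both cases $|p|$ lies between positive constants on $D'$, and
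\begin{equation}\label{divp}
\dv\big(p/|p|^2\big)=0\qquad\text{in }D'.
\end{equation}
Fix a ball $D''$ with $\overline D\subset D''\Subset D'$, and write $\delta_yg=g(\cdot+y)-g$.

\subsubsection*{Step 1) Regularity of the phase}
We claim that
\begin{equation}\label{omega}
\omega(\epsilon):=\sup_{|y|\le\epsilon}\|\delta_yp\|_{L^3(D'')}=o(\epsilon^{1/3}).
\end{equation}
Let $h$ be $\varphi$ in the plane case and $1/\varphi$ in the spherical case. Then $Lh=0$, the gradient $\nabla h$ is bounded, and $p$ is a smooth function of $(h,\nabla h)$.

If $\gamma\in C^\alpha$ with $1/3<\alpha<1$, then $h\in C^{1,\alpha}_{\rm loc}$ by Schauder theory \cite[Section 8.11]{GT}, and \eqref{omega} follows.

If $\gamma-1\in H^{1/2}$, then \eqref{littleo} holds by Plancherel's theorem and dominated convergence. We have $L(\delta_yh)=-\dv(\delta_y\gamma\,\nabla h(\cdot+y))$, so Caccioppoli's inequality gives
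\[
\|\delta_y\nabla h\|_{L^2(D'')}^2\le C\big(\|\delta_y\gamma\|_{L^2}^2+|y|^2\big)=o(|y|).
\]
As $p$ is bounded, $\int_{D''}|\delta_yp|^3\le C\int_{D''}|\delta_yp|^2=o(|y|)$. This proves \eqref{omega}.

\subsubsection*{Step 2) A conservation law}
Put $e=p/|p|$. We claim that
\begin{equation}\label{virial}
\int\big(e\cdot(DY)e-\log|p|\,\dv Y\big)\,dx=0\qquad\text{for all }Y\in C_c^\infty(D'';\R^n).
\end{equation}
Choose $W\in C_c^\infty(\R^n)$ equal to $\log|\cdot|$ near a closed annulus containing the values of $p$. Then \eqref{divp} reads $\dv\nabla W(p)=0$. Let a subscript $\epsilon$ denote convolution with a standard mollifier $\rho_\epsilon$. Taylor expansion at $p(x)$ and Jensen's inequality give
\[
|(\nabla W(p))_\epsilon-\nabla W(p_\epsilon)|(x)\le C\int\rho_\epsilon(y)\,|p(x-y)-p(x)|^2\,dy .
\]
So this difference is $O(\omega(\epsilon)^2)$ in $L^{3/2}(D'')$. Also $\nabla(Y\cdot p_\epsilon)$ is $O(1+\omega(\epsilon)/\epsilon)$ in $L^3$. Since $(\nabla W(p))_\epsilon$ is divergence free, \eqref{omega} implies
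\[
\int\nabla W(p_\epsilon)\cdot\nabla(Y\cdot p_\epsilon)\,dx\longrightarrow0 .
\]
The matrix $Dp_\epsilon$ is symmetric, so the integrand equals
\[
\sum_{i,j}\partial_iW(p_\epsilon)\,\partial_iY_j\,p_{\epsilon,j}+Y\cdot\nabla\big(W(p_\epsilon)\big).
\]
Integrating the last term by parts and letting $\epsilon\to0$ proves \eqref{virial}.

\subsubsection*{Step 3) The choice of vector field}
Identity \eqref{virial} also holds for the homogeneous medium, where $e=e^0:=\nabla\varphi^0$. The two integrands agree outside $D$. Hence, for any smooth field $Y$ that is divergence free near $\overline D$,
\[
\int_D\big(e\cdot(DY)e-e^0\cdot(DY)e^0\big)\,dx=0 .
\]
Take $Y=x-n(x_1,0,\dots,0)$ in the plane case and $Y=x/|x|^3$ in the spherical case. In both cases $DY$ is a positive multiple of $I-n\,e^0\otimes e^0$, so the integrand is a positive multiple of $1-(e\cdot e^0)^2$. Therefore $\nabla\varphi$ is parallel to $\nabla\varphi^0$ almost everywhere, and $\varphi$ is constant on each level set of $\varphi^0$. No level set is contained in $D$. Thus $\varphi=\varphi^0$, and $\gamma=1$ by \eqref{eik}.
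\end{proof}

\begin{proposition}\label{poly}
Let $n=3$. Suppose that $\gamma$ is constant on each of finitely many polyhedra with disjoint interiors and equals $1$ elsewhere. If $\gamma$ is invisible to the spherical pulse, then $\gamma=1$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the unbounded component of the complement of $\operatorname{supp}(\gamma-1)$. The function $1/\varphi$ is harmonic in $\Omega\setminus\{0\}$, so $\varphi=|x|$ in $\Omega$. If $\gamma\not\equiv1$, some flat open piece of $\partial\Omega$ has a constant value $\gamma\ne1$ on its other side. By reflection, $\varphi$ is smooth up to this piece from each side.

Let $\nu$ be the unit normal and put $c=\nu\cdot x/|x|$. The tangential gradient of $\varphi$ and the flux $\gamma\partial_\nu\varphi$ are continuous, so \eqref{eik} gives $\gamma(1-c^2)+c^2/\gamma=1$. Thus $c^2=\gamma/(1+\gamma)$ is a positive constant. This is impossible, because $\nu\cdot x$ is constant on the piece and $|x|$ is not.
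\end{proof}

\section{Invisible media below the threshold}\label{S4}

Call a pair $(p,B)\in\R^n\times\R^n$ with $p\cdot B=1$ a \emph{state}. It is \emph{isotropic} if $p$ and $B$ are parallel. In that case $B=\gamma p$ and $\gamma|p|^2=1$ with $\gamma=|B|^2$. By Proposition \ref{phase}, we need a bounded field of isotropic states with $p=\nabla\varphi$ and $\dv B=0$, such that $\varphi=x_1$ outside a compact subset of $D$.

The \emph{pull-back} of a state by a matrix $M$ of determinant one is the state $(M^Tp,M^{-1}B)$. We control the size of states by the locally Lipschitz function
\[
f(p,B)=|p|^2+|B|^2+2|p\wedge B| .
\]
We have $f\ge2$, with equality only when $p=B$, and $f=\gamma+1/\gamma$ on isotropic states.

\subsection*{Step 1) Splitting a state}

\begin{lemma}\label{split}
Let $(p,B)$ be a state that is not isotropic. There are an orthonormal basis $e_1,\dots,e_n$ and numbers $t_-<0<t_+$, with $t_+-t_-\le f(p,B)$, such that the pull-back $(p_t,B_t)$ by $I+t\,e_1\otimes e_2$ is isotropic for $t=t_\pm$ and satisfies
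\[
f(p_t,B_t)=f(p,B)\qquad\text{for }t_-\le t\le t_+ .
\]
\end{lemma}

\begin{proof}
Let $J$ be the quarter turn of the plane spanned by $p$ and $B$ for which $p\cdot JB>0$. Then $f:=f(p,B)=|p+JB|^2$. Take $e_2=(p+JB)/\sqrt f$ and $e_1=-Je_2$. In these coordinates $p_1=B_2=:\beta$ and $p_2+B_1=\sqrt f$, and $p\cdot B=1$ gives $\beta=1/\sqrt f$. Now
\[
p_t=(\beta,\,p_2+t\beta),\qquad B_t=(B_1-t\beta,\,\beta),
\]
so $p_t+JB_t$ does not depend on $t$. The quadratic
\[
p_t\cdot JB_t=(p_2+t\beta)(B_1-t\beta)-\beta^2
\]
is concave and positive at $t=0$. Its roots $t_\pm$ give isotropic states, and $t_+-t_-=\sqrt{f^2-4}$. Between the roots, $f(p_t,B_t)=|p_t+JB_t|^2=f$.
\end{proof}

\subsection*{Step 2) Cutting off a laminate}

\begin{lemma}\label{plate}
There are $C>0$ and $\eta_*\in(0,1/4]$, depending only on $n$, with the following property. Let $0<a\le1/2$, $|\tau|\le3$, $0<\eta\le\eta_*$, and let $K\ge2\eta^{-2}$ be an integer. Then there are a partition of $[-K,K]^n$ into at most $CK$ convex cells and a continuous map $\Psi:\R^n\to\R^n$, equal to the identity outside this cube, such that:
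\begin{itemize}
\item[(a)] on each cell $\Psi$ is affine, $\det D\Psi=1$, and $D\Psi$ is within $C\eta$ of the segment $\{I+t\tau\,e_1\otimes e_2:\ a-1\le t\le a\}$;
\item[(b)] on a nonempty family of cells, the core cells, $D\Psi$ is an endpoint of this segment;
\item[(c)] every other cell has volume and surface area at most $C\eta^{-2}K^{n-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $c=a(1-a)$. Define a function $S(\xi,y)$, even in each variable and zero for $|\xi|+|y|\ge1$, by the following table.
\[
\begin{array}{l|l}
\text{polygon with vertices}&2S\\ \hline
(0,0),\ (\eta,0),\ (\eta,a),\ (0,a)&c-c\,\xi^2/\eta-(1-a)y^2\\
(0,a),\ (\eta,a),\ (0,1)&a(1-y)^2-c\,\xi^2/\eta\\
(\eta,0),\ (1,0),\ (\eta,a)&c(1-\xi)^2/(1-\eta)-(1-a)y^2\\
(\eta,a),\ (1,0),\ (0,1)&c(1-\xi-y)^2/(1-a-\eta)
\end{array}
\]
The values and gradients agree at common vertices, and the gradients are affine on each piece. So $S\in C^1(\R^2)$. Moreover $a-1\le S_{yy}\le a+C\eta$, and $S_{yy}(0,y)\in\{a-1,a\}$ for almost every $|y|<1$.

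Set $H(\xi,y,r)=r^2S(\xi/r,y/r)$ for $r>0$ and $H(\xi,y,0)=0$. This is a $C^1$ function supported in $|\xi|+|y|\le r$. On each of boundedly many convex polyhedral cones it is a quadratic form with coefficients $O(1/\eta)$.

Write $x''=(x_3,\dots,x_n)$, with $|x''|_\infty=0$ if $n=2$, and put $K'=K-\eta^{-2}$. On the plate $|x_1|\le K$, $|y|\le1$, $|x''|_\infty\le K$ define
\[
\Sigma(x_1,y,x'')=\tau H\big(\eta^2(|x_1|-K')_+,\ y,\ 1-\eta^2(|x''|_\infty-K')_+\big).
\]
The functions $\partial_1\Sigma$ and $\partial_y\Sigma$ are piecewise affine and vanish on the boundary of the plate. They are continuous because $H_\xi(0,y,r)=0$. All their first derivatives are $O(\eta)$, with the exception of $\partial_y^2\Sigma=\tau S_{yy}$. We use $\Sigma$ as a generating function:
\[
x=(x_1,\ y+\partial_1\Sigma,\ x''),\qquad \Psi(x)=(x_1+\partial_y\Sigma,\ y,\ x'').
\]
For small $\eta_*$ the first formula is a piecewise affine homeomorphism of the plate, with derivative $I+O(\eta)$. Both formulas have Jacobian $1+\partial_1\partial_y\Sigma$, so $\det D\Psi=1$. This gives (a), on a bounded number of convex cells.

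Where $|x_1|\le K'$ and $|x''|_\infty\le K'$, we have $\Psi(x)=x+\tau S_y(0,x_2)e_1$. This gives (b). Each remaining cell lies in a box with one side $2$, one side $\eta^{-2}$ and $n-2$ sides $2K$. As the cell is convex, this gives (c). Finally, stack $K$ translates of the plate in the $x_2$ direction.
\end{proof}

\subsection*{Step 3) The iteration}

We first record a covering estimate. Let $P$ be a convex polytope of volume $V$ and surface area $A$. Up to a null set it is the union of its maximal dyadic cubes, in any chosen orthonormal frame. Those of side $r$ lie within $2\sqrt n\,r$ of $\partial P$, so their total volume is at most $C\min(V,Ar)$. Writing $r_Q$ for the side of $Q$ and summing over dyadic $r$, we get
\begin{equation}\label{whitney}
\sum_Qr_Q^{\,n-\sigma}\le C_\sigma V^{1-\sigma}A^\sigma,\qquad0<\sigma<1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Suppose that $\varphi$ is affine and $B$ is constant on a cube. Let $\Psi$ be a map from Lemma \ref{plate}, transported to that cube by a similarity. Replace $(\varphi,B)$ on the cube by $(\varphi\circ\Psi,(D\Psi)^{-1}B)$. This pulls the state back by $D\Psi$ and does not change $\varphi$ on the boundary of the cube. By the Piola identity it does not change the distribution $\dv B$.

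Fix a small $\eta_0>0$ and put
\[
\eta_j=\eta_0(j+1)^{-2},\qquad K_j=\lceil2^{j+1}\eta_j^{-2}\rceil .
\]
Start from $\varphi=x_1$, $B=\nabla x_1$. Make one replacement on a closed cube in $D$, in the standard frame, with $a=1/2$, $\tau=\eta=\eta_0$ and $K=K_0$. Call the result $(\varphi_1,B_1)$. It satisfies $f\le2+C\eta_0$, and its states on the core cells are not isotropic.

Given $(\varphi_j,B_j)$, divide every cell with a non-isotropic state into maximal dyadic cubes, in the frame that Lemma \ref{split} assigns to that state. Let $\mathcal Q_j$ be the family of all these cubes. On each of them make the replacement with $\eta=\eta_j$, $K=K_j$, and with $a\le1/2$ and $\tau$ chosen so that
\[
\{\tau(a-1),\tau a\}=\{t_-,t_+\}.
\]
This defines $(\varphi_{j+1},B_{j+1})$. By Lemmas \ref{split} and \ref{plate}(a), $\sup f$ increases by at most $C\eta_j$. Hence $f\le2+C\eta_0\le3$ at all stages, and $|\tau|\le3$ as required.

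The new core cells are isotropic and are never modified again. By Lemma \ref{plate}(c), the other cells occupy at most a fraction $C2^{-j}$ of each cube. So the fields converge boundedly almost everywhere to a field $(\nabla\varphi,B)$ of isotropic states with $\dv B=0$. By Proposition \ref{phase}, the medium $\gamma=|B|^2$ is invisible. Since $\gamma+1/\gamma\le2+C\eta_0$, we have $\|\gamma-1\|_{L^\infty}<\varepsilon$ for small $\eta_0$. On the core cells of the cubes in $\mathcal Q_1$ we have $f>2$, so $\gamma\ne1$ there.

It remains to prove the regularity. Fix $0<\sigma<1$ and put $m_j=\sum_{Q\in\mathcal Q_j}r_Q^{\,n-\sigma}$. By \eqref{whitney}, $m_1<\infty$. By \eqref{whitney} and Lemma \ref{plate}(c), the non-core cells of $[-K,K]^n$ contribute at most $C_\sigma\eta^{-2}K^{n-1}$ to such a sum. Rescaling gives
\[
m_{j+1}\le C_\sigma\eta_j^{-2}K_j^{\sigma-1}m_j\le C_{\sigma,\eta_0}(j+1)^4\,2^{-(1-\sigma)j}\,m_j .
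\]
Thus $m_j$ decays faster than any exponential, and $\sum_jK_j^\sigma m_j<\infty$.

Let $g$ be the change in $B$ on a cube $Q\in\mathcal Q_j$. It has $L^1$ norm at most $Cr_Q^n$ and total variation at most $CK_jr_Q^{n-1}$. Hence $\|\delta_yg\|_{L^1}\le CK_j^\sigma r_Q^{\,n-\sigma}|y|^\sigma$. Summing over $Q$ and $j$, and adding the contribution of $B_1$, we obtain
\[
\|\delta_y\gamma\|_{L^2}^2\le C\|\delta_yB\|_{L^1}\le C_{\sigma,\eta_0}|y|^\sigma .
\]
So $\gamma-1\in H^s$ for $s<\sigma/2$. The construction does not depend on $\sigma$, which completes the proof.
\end{proof}

\section{Constructing the invisible octagon}\label{S5}

We construct a piecewise affine, area preserving homeomorphism $G$ of the plane, and take $\varphi$ to be the first component of $G^{-1}$. The cells form a pinwheel with four thin strips, shown in Figure \ref{fig}. We proceed as follows:
\begin{enumerate}
\item[1)] we write down the jump conditions across an edge;
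\item[2)] we assign a matrix $DG$ to each cell, which prescribes the directions of the edges;
\item[3)] we find vertices that realize these directions;
\item[4)] we fill in the central square by conservation of area.
\end{enumerate}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=3.1]
\foreach \r in {0,90,180,270}{
\begin{scope}[rotate=\r]
\draw[line width=2.6pt,gray!70] (-1,-.236)--(1,1);
\draw (-1,-1)--(-1,1);
\draw (-.236,-.236)--(-.236,1);
\end{scope}}
\fill (-1,-.236) circle(.015) node[left]{$P$};
\fill (1,1) circle(.015) node[above right]{$R$};
\fill (-1,1) circle(.015) node[above left]{$JR$};
\fill (-.236,1) circle(.015) node[above]{$J^{-1}P$};
\fill (-.236,.236) circle(.015) node[below right]{$Q$};
\fill (-.447,.106) circle(.015);
\node at (-.57,.14){$Z$};
\node at (-.83,.3){$\mathcal W$};
\node at (-.5,.68){$\mathcal N$};
\node at (-.52,-.12){$\mathcal S$};
\node at (-.31,.04){$\mathcal E$};
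\end{tikzpicture}
\caption{The cells in the coordinates $(X,Y)$, in the limit $d\to0$. The thick lines are the strips.}\label{fig}
\end{figure}

\subsection*{Step 1) The jump conditions}

Use the coordinates $X=x_1+x_2$ and $Y=x_2-x_1$, and let $J(X,Y)=(-Y,X)$ be the quarter turn. To a \emph{label} $(\lambda,\theta)\in\R^2$ we attach the matrix, in the coordinates $(x_1,x_2)$,
\[
M(\lambda,\theta)=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}
\begin{pmatrix}e^\lambda&0\\0&e^{-\lambda}\end{pmatrix}.
\]
Let $\gd a=2\arctan e^a-\pi/2$, an odd function with derivative $1/\cosh a$. Put
\[
\langle a\rangle=(a,\gd a),\qquad(\lambda,\theta)^*=(-\lambda,\theta).
\]

\begin{lemma}\label{jump}
Let $(\lambda,\theta)$ and $(\lambda',\theta')$ be labels, and put $\kappa=\tanh\frac{\lambda+\lambda'}2$. Their matrices agree on the tangent of an edge in each of the following cases.
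\begin{itemize}
\item Type $+$: the labels differ by some $\langle a\rangle$, and the edge has direction $(1,\kappa)$ in the coordinates $(X,Y)$.
\item Type $-$: the labels differ by some $\langle a\rangle^*$, and the edge has direction $(\kappa,1)$.
\end{itemize}
Applying $J$ to the edge and $*$ to the labels interchanges the two types.
\end{lemma}

\begin{proof}
In the coordinates $(x_1,x_2)$ the tangent is parallel to $(1,\pm e^{\lambda+\lambda'})$. In complex notation the two images of this vector are $e^{i\theta}(e^\lambda\pm ie^{\lambda'})$ and $e^{i\theta'}(e^{\lambda'}\pm ie^\lambda)$. They are equal when $\theta'-\theta=\pm\gd(\lambda'-\lambda)$. The last assertion follows from $J(1,\kappa)=(-\kappa,1)$.
\end{proof}

\subsection*{Step 2) The cells and their labels}

The vertices are eight points $P,R,U_1,U_2,U_3,V_1,V_2,V_3$, to be located in Step 3, and their images under powers of $J$. Put
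\begin{gather*}
U_0=V_0=P,\qquad U_6=V_6=R,\\
U_4=J^{-1}V_1,\quad U_5=J^{-1}U_1,\quad V_4=J^{-1}V_2,\quad V_5=J^{-1}U_2 .
\end{gather*}
The chains $U_0\cdots U_6$ and $V_0\cdots V_6$ will be the upper and lower sides of the strip from $P$ to $R$. The strip consists of the cells
\[
\Sigma_m=(V_{m-1},V_m,U_m,U_{m-1}),\qquad1\le m\le6 .
\]
Here $\Sigma_1$ and $\Sigma_6$ are triangles, and $\Sigma_2=J\Sigma_5$ is the crossing of two strips. We also use the cells
\begin{align*}
\mathcal W&=(P,U_1,JR),&\mathcal N&=(U_2,U_3,J^{-1}P,JR),\\
\mathcal S&=(P,JU_3,V_1),&\mathcal E&=(JV_3,V_3,V_2).
\end{align*}
These cells form nine orbits under $J$. Together with the central square $(V_3,JV_3,J^2V_3,J^3V_3)$ we have $37$ cells.

We denote the label of a cell by the same letter as the cell. The exterior has label $0$, and rotating a cell by $J$ applies $*$ to its label. The central square is left unlabelled. For parameters $A>0$ and $b,c,d$, set
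\begin{align*}
\mathcal W&=(c,-\gd c),&\Sigma_1&=\mathcal W+\langle A\rangle,\\
\mathcal S&=\Sigma_1-\langle A-b\rangle,&\Sigma_2&=\Sigma_1+\langle A\rangle^*,\\
\Sigma_3&=\Sigma_2-\langle A-d\rangle^*,&\mathcal N&=\Sigma_3-\langle A\rangle,\\
\mathcal E&=\Sigma_3-\langle A-b\rangle,&\Sigma_4&=\mathcal S^*+\langle A\rangle,\\
\Sigma_5&=\Sigma_2^*,&\Sigma_6&=\mathcal W^*+\langle A\rangle .
\end{align*}

Apart from the sides of the central square there are $16$ orbits of edges. Twelve are represented by the two chains. The labels across them are as follows.
\[
\begin{array}{c|cccccc}
m&1&2&3&4&5&6\\ \hline
\text{above }\Sigma_m&\mathcal W&\Sigma_6^*&\mathcal N&\mathcal S^*&\Sigma_1^*&\mathcal W^*\\
\text{below }\Sigma_m&\mathcal S&\Sigma_4^*&\mathcal E&\mathcal E^*&\Sigma_3^*&\mathcal N^*
\end{array}
\]
In every column, $\Sigma_m$ exceeds the label above it by $\langle A\rangle$. It exceeds the label below it by $\langle A-b\rangle$ if $m\le3$, and by $\langle A-d\rangle$ if $m\ge4$. We give these twelve edges type $+$. The other four are
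\[
\begin{array}{c|cccc}
\text{edge}&[P,JR]&[J^{-1}P,JR]&[U_3,J^{-1}P]&[V_3,U_3]\\ \hline
\text{difference of labels}&\mathcal W&\mathcal N&\mathcal S^*-\mathcal N&\mathcal S^*-\mathcal N\\
\text{type}&-&+&-&-
\end{array}
\]
The difference $\mathcal W=\langle-c\rangle^*$ has the required form. The other three have it exactly when
\begin{equation}\label{labels}
\begin{aligned}
\gd A-\gd(A-d)&=\gd c+\gd(c-d),\\
\gd(A-d)-\gd(A-b)&=\gd(2c+b-d).
\end{aligned}
\end{equation}

Put $k=\tanh(A/2)$ and $s=1/\cosh A=(1-k^2)/(1+k^2)$. From now on $k$ ranges over a small closed interval around
\[
k_0=\frac{\sqrt5-1}2 .
\]
At $b=c=d=0$ the system \eqref{labels} linearizes to $sd=2c-d$ and $s(b-d)=2c+b-d$. By the implicit function theorem it has a smooth solution for small $d$, with
\begin{equation}\label{bc}
c=\frac{1+s}2\,d+O(d^2),\qquad b=-\frac{1-k^2}{k^2}\,d+O(d^2).
\end{equation}

Lemma \ref{jump} now prescribes the direction of each of the $16$ edges as a smooth function of $(k,d)$. For $m=1,3,4,6$, both chain edges of $\Sigma_m$ have slope $k+O(d)$, and
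\begin{equation}\label{slopes}
\text{upper slope}-\text{lower slope}=-\frac{1-k^2}2\,\beta_m+O(d^2),
\end{equation}
where $\beta_1=\beta_3=b$ and $\beta_4=\beta_6=d$. For $m=2,5$, both have slope $-k+O(d)$. Up to $O(d)$, the edge $[V_m,U_m]$ has direction $(k,1)$ for $m=1,2,4,5$ and direction $(\tanh A,1)$ for $m=3$. To the same accuracy, $[J^{-1}P,JR]$ is horizontal, while $[P,JR]$ and $[U_3,J^{-1}P]$ are vertical.

\subsection*{Step 3) Locating the vertices}

Normalize the $X$ coordinate of $P$ to be $-1$. Impose the prescribed directions on all the edges except $[V_5,R]$, allowing edges of length zero. This is a system of $15$ linear equations for the $15$ remaining coordinates.

We first solve it for $d=0$. If $U_{m-1}=V_{m-1}$, then $U_m-V_m$ is parallel to two independent directions and so vanishes. Hence $U_m=V_m$ for $m\le5$. The equality $U_4=V_4$ gives $V_1=V_2$. So the points $U_1,U_2,V_1,V_2$ coincide at a point $Z$, and $U_4=U_5=J^{-1}Z$. The whole upper chain therefore lies on one line $\ell$ of slope $k$. The horizontal and vertical edges then give
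\[
R=(1,1),\qquad P=(-1,q),\qquad q:=1-2k,
\]
and show that $Q:=U_3$ is the point of $\ell$ with $X=q$. Finally $Z=\ell\cap J\ell$. These points do solve the system, so it has exactly one solution. At $k=k_0$,
\[
P\approx(-1,-0.236),\qquad Z\approx(-0.447,0.106),\qquad Q\approx(-0.236,0.236).
\]
Thus $P,Z,Q,J^{-1}Z,R$ are distinct and lie in this order on $\ell$.

The system is therefore nonsingular for small $d$, and its solution is smooth in $(k,d)$. In particular $U_m-V_m=O(d)$. To impose the last condition we follow the thickness of the strip. For $m\le5$, let $g_m$ be the value of the linear form $Y-kX$ on $U_m-V_m$. Let $g_6$ be the height of $R$ above the line through $V_5$ that has the slope prescribed for $[V_5,R]$. We need $g_6=0$.

Let $X_m$ be the $X$ coordinate of $U_m$ at $d=0$. By \eqref{slopes},
\[
g_m-g_{m-1}=-\frac{1-k^2}2\,\beta_m(X_m-X_{m-1})+O(d^2),\qquad m=1,3,4,6 .
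\]
For $m=2,5$, the quadrilateral $\Sigma_m$ has sides of length $O(d)$. Its opposite sides are parallel up to $O(d)$ and its adjacent sides are transversal. Hence $g_m-g_{m-1}=O(d^2)$. Using $g_0=0$ and \eqref{bc}, we obtain
\begin{equation}\label{tent}
g_m=\frac{1-k^2}2\,T(X_m)\,d+O(d^2),
\end{equation}
where
\[
T(X)=\frac{1-k^2}{k^2}\big(\min(X,q)+1\big)-(X-q)_+ .
\]
In particular,
\[
T(1)=\frac{(1-k^2)(2-2k)}{k^2}-2k=\frac{2(1-k-k^2)}{k^2},
\]
which changes sign at $k_0$. By the intermediate value theorem, for each small $d>0$ there is $k=k(d)$ with $g_6=0$, and $k(d)\to k_0$ as $d\to0$. All $16$ edges now have their prescribed directions.

We check that the cells do not overlap. At $k=k_0$ the function $T$ is positive on $(-1,1)$, so \eqref{tent} gives $g_1,\dots,g_5>0$ for small $d>0$. Hence each $U_m-V_m$ with $1\le m\le5$ is a positive multiple of a vector close to $(k,1)$ or $(\tanh A,1)$. It follows that
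\[
V_2-V_1=-J(U_4-V_4),\qquad U_2-U_1=-J(U_5-V_5)
\]
are positive multiples of vectors close to $(1,-k)$. So every $\Sigma_m$ is convex and positively oriented. The same holds for $\mathcal W,\mathcal N,\mathcal S,\mathcal E$ and the central square, because they converge to the nondegenerate convex polygons of Figure \ref{fig}.

In the sum of the oriented boundaries of the $37$ cells, all edges cancel except the orbits of $[J^{-1}P,JR]$ and $[JR,P]$. These form a simple octagon close to the boundary of $[-1,1]^2$. Comparing winding numbers shows that the cells tile this octagon.

\subsection*{Step 4) The central square and the medium}

\begin{proof}[Proof of Theorem \ref{T1}]
Outside the central square, consider the piecewise constant matrix field $M(\lambda,\theta)$. It is curl free by Lemma \ref{jump}. Its period around the square vanishes, because $M=I$ outside the octagon. So $M=DG$ for a continuous piecewise affine map $G$ that is the identity outside the octagon. Since $JM(\lambda,\theta)J^{-1}=M(-\lambda,\theta)$, the map $G$ commutes with $J$.

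In the complex notation $z=x_1+ix_2$, put $\mu=G(V_3)/V_3$. Then $G(z)=\mu z$ at the four vertices of the central square. This also holds on its sides, where $G$ is affine. Extend $G$ to the square by the same formula. A Lipschitz map that is the identity outside a compact set satisfies
\[
\int_{\R^2}(\det DG-1)\,dx=0 .
\]
Since $\det DG=1$ off the square, we conclude that $|\mu|=1$. So the square has the label $(0,\arg\mu)$.

The map $G$ is piecewise affine with positive Jacobian, hence open. It has degree one, so almost every point has exactly one preimage. An open map with this property is injective, and so $G$ is a homeomorphism.

Write $G^{-1}=(\varphi,\psi)$. On the image of a cell with label $(\lambda,\theta)$ put $\gamma=e^{2\lambda}$. There we have
\[
\nabla\varphi=e^{-\lambda}(\cos\theta,\sin\theta),\qquad\nabla\psi=e^{\lambda}(-\sin\theta,\cos\theta).
\]
Hence $\gamma|\nabla\varphi|^2=1$, and $\gamma\nabla\varphi=(\partial_2\psi,-\partial_1\psi)$ is divergence free. Outside the octagon $\varphi=x_1$ and $\gamma=1$. By Proposition \ref{phase}, $\gamma$ is invisible to the plane pulse.

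The images of the $37$ cells tile the same octagon. Up to sign, the jumps of $\lambda$ across the edges are
\[
A,\quad A-b,\quad A-d,\quad c,\quad c-d,\quad 2c+b-d,\quad c+b-d .
\]
By \eqref{bc}, none of them vanishes for small $d>0$.
\end{proof}

\begin{remark}
The construction gives one medium for each small $d>0$. As $d\to0$, the value of $\gamma$ tends to $9+4\sqrt5$ on two of the strips and to $9-4\sqrt5$ on the other two, away from their crossings. It tends to $1$ on all other cells.
\end{remark}

\end{document}
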